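\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newenvironment{Properties}
{\begin{list}{}{\setlength{\leftmargin}{0pt}\setlength{\labelwidth}{0pt}%
\setlength{\itemindent}{\labelsep}\setlength{\itemsep}{4pt}%
\renewcommand{\makelabel}[1]{\textsc{##1.}}}}{\end{list}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\textbf}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Spectral almost periodicity of Reeb flows]{Spectral almost periodicity of Reeb flows with finitely many closed orbits}
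\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D40; Secondary 37J46, 37J55}
\keywords{Spectral invariants, Reeb pseudo-rotations, symplectic cohomology, Lagrangian recurrence, closing lemma}

\begin{abstract}
The model for a convex hypersurface of $\R^{2n}$ with finitely many closed characteristics is an irrational ellipsoid, whose flow is dense in a torus action. Other examples are known to be ergodic. We prove that, from the point of view of spectral invariants, the torus action is always present. Every dynamically convex Reeb flow on the boundary of a star-shaped domain with finitely many prime closed orbits, degenerate or not, is almost periodic in the spectral metric, with an explicit linear estimate. As applications, we prove for all such flows Poincar\'e recurrence of Lagrangian and Legendrian submanifolds and the strong closing property, as well as $C^0$-rigidity when the periods are sufficiently Liouville.
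\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Spectral invariants go back to Viterbo \cite{Vi}. Floer-theoretic versions were constructed by Schwarz \cite{Sc} and Oh \cite{Oh} on closed manifolds, by Frauenfelder--Schlenk \cite{FS} on convex ones, and by Leclercq--Zapolsky \cite{LZ} for monotone Lagrangians. In each of these settings the triangle inequality converts identities in a ring into constraints on dynamics.

A striking instance is the theorem of Ginzburg--G\"urel \cite{GG2} that the iterates of a pseudo-rotation of $\C P^n$ return arbitrarily close to the identity in the spectral norm. It lies behind Lagrangian Poincar\'e recurrence \cite{GG2,KS}, $C^0$-rigidity results \cite{GG2,JS}, and the strong closing lemma \cite{CS} for these maps. Its source is the invertibility of the point class in the quantum homology of $\C P^n$.

The classical setting for questions about periodic orbits is that of convex energy hypersurfaces in $\R^{2n}$. Here the relevant ring, symplectic cohomology, is zero. In this paper we show that finiteness of the set of closed orbits nevertheless produces invertible classes at finite slopes, and we deduce that the flow is almost periodic.

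\subsection{Main result}\label{subsec:main}

Throughout, $n\geq 2$ and $W\subset\R^{2n}$ is a compact star-shaped domain whose boundary $Y$ is smooth and transverse to the radial vector field. The radial Liouville form $\lambda$ restricts to a contact form $\alpha$ on $Y$. Let $r$ be the function on $\R^{2n}$ which is homogeneous of degree two and equals $1$ on $Y$. Its Hamiltonian flow $\Phi^t$ on $\R^{2n}\setminus\{0\}$ commutes with dilations and restricts to the Reeb flow on $Y$. We put
$$W^\circ=\{0<r<1\}\,.$$

The flow is \tb{dynamically convex} if $\mu_-(y)\geq n+1$ for every closed Reeb orbit $y$, where $\mu_-$ is the lower semicontinuous extension of the Conley--Zehnder index. This holds when $Y$ is convex with positive curvature \cite{HWZ,Lo}. The following is assumed in the whole paper.

\medskip

\tb{Assumption (P):} The Reeb flow on $Y$ is dynamically convex and has finitely many prime closed orbits $x_1,\dots,x_q$.

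\medskip

No nondegeneracy is required. Besides irrational ellipsoids, examples include the ergodic flows of Katok \cite{Ka}.

Let $a_i$ be the period of $x_i$. Let $m$ be twice the least common multiple of the orders of the roots of unity among the Floquet multipliers of the $x_i$, with $m=2$ if there are none. For $T\in\R$ set
$$\|T\|=\max_i\ \dist(T,\,ma_i\Z)\,.$$
For each $\eps>0$ the set $\{T: \|T\|<\eps\}$ is \tb{relatively dense}, that is, it meets every sufficiently long interval. Finally, $\gamma$ denotes the spectral norm on $\Ham_c(\R^{2n})$ with coefficients in $\F_2$, see \S\ref{subsec:spectral}.

\begin{theo}\label{thm:main}
There is $\eps_0>0$ such that the following properties hold for every $T$ with $\|T\|<\eps_0$.
\begin{Properties}
\item[Almost periodicity] For every $\psi\in\Ham_c(W^\circ)$,
$$\gamma\big(\Phi^{-T}\psi\,\Phi^{T}\psi^{-1}\big)\leq 4\|T\|\,.$$
\item[Fixed points] Let $\{\chi_\sigma\}_{\sigma\in[0,1]}$ be a Hamiltonian isotopy with compact support in $W^\circ$, starting at the identity. If $\gamma(\chi_1)>4\|T\|$, then $\Phi^T\chi_\sigma$ has a fixed point in $W^\circ$ for some $\sigma$.
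\end{Properties}
\end{theo}

\noindent This is proved in \S\ref{sec:bounds}. The point of the first estimate is that it is uniform in $\psi$. To rephrase it, let
$$D(S,T)=\sup_{\psi\in\Ham_c(W^\circ)}\gamma\big(\Phi^{S-T}\psi\,\Phi^{T-S}\psi^{-1}\big)\,.$$
This is the uniform distance between $\Phi^S$ and $\Phi^T$, acting by conjugation as isometries of $(\Ham_c(W^\circ),\gamma)$.

\begin{coro}\label{cor:torus}
The function $D$ is a translation invariant metric on $\R$. The completion of the group $(\R,D)$ is a torus of dimension at least $2$ and at most $q$.
\end{coro}

\subsection{Overview of the proof}

Let $\Sigma=\bigcup_i a_i\Z$. For $t\in\R\setminus\Sigma$, of either sign, let $A_t$ be the integral Floer cohomology of a Hamiltonian equal to $tr$ at infinity. If $\Phi^T$ were the identity, the loop $\{\Phi^t\}_{t\in[0,T]}$ and its inverse would be expected to give mutually inverse classes at slopes slightly above $T$ and $-T$, as in the Seidel representation \cite{Se1}. We prove that such classes exist although there is no loop.

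\begin{theo}\label{thm:invertible}
There is $\eps_0>0$ such that, whenever $\|T\|<\eps<\eps_0$, there are classes $e_\pm\in A_{\pm T+\eps}$ whose product $e_+e_-\in A_{2\eps}$ is an odd multiple of the unit.
\end{theo}

Theorem \ref{thm:main} follows from this by the formal properties of spectral invariants. The proof of Theorem \ref{thm:invertible} starts from the result of \c{C}ineli--Ginzburg--G\"urel \cite{CGG3} that $A_t\cong\Z$ for all $t$. We take $e_\pm$ to be generators. Their degrees, together with Seidel's equivariant pair-of-pants product, show that the powers $e_\pm^N$ are nonzero modulo $2$, where $N$ is a large power of $2$.

The difficulty is that $e_+$ and $e_-$ could still annihilate one another, like two functions with disjoint supports. To exclude this we observe that multiplication by an $N$-th power commutes with the Batalin--Vilkovisky operator modulo $N$. This allows us to carry the relation $e_\pm^N\cdot1\neq0$ across all the periods up to a fixed slope $S$. By duality, a fixed class $z\in A_{-S}$ is then divisible by both $e_+^N$ and $e_-^N$, up to factors of bounded $2$-adic valuation. We choose $S$ so that $z^2\neq0$, and this forces $e_+e_-\neq 0$.

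\subsection{Applications to dynamics}

The \tb{spectral capacity} of a compact set $Z\subset\R^{2n}$ is
$$c(Z)=\inf_U\ \sup\{\gamma(\psi) : \psi\in\Ham_c(U)\}\,,$$
where $U$ ranges over the open neighborhoods of $Z$.

\begin{theo}\label{thm:dynamics}
A Reeb flow satisfying \tb{(P)} has the following properties.
\begin{Properties}
\item[Lagrangian recurrence] If $Z\subset W^\circ$ is compact and $\|T\|<\min\{\eps_0,c(Z)/4\}$, then $\Phi^T(Z)\cap Z\neq\emptyset$. In particular, for every closed Lagrangian $L\subset\R^{2n}\setminus\{0\}$ the set of $T$ with $\Phi^T(L)\cap L\neq\emptyset$ is relatively dense.
\item[Legendrian recurrence] Every closed Legendrian $\Lambda\subset Y$ has infinitely many Reeb chords. Their lengths form a relatively dense subset of $(0,\infty)$.
\item[Strong closing] For every smooth $b\colon Y\to[0,\infty)$ which is not identically zero, there is $s\in[0,1]$ such that $(1+sb)\alpha$ has a closed Reeb orbit meeting $\supp b$.
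\item[$C^0$-rigidity] There is $C>0$ such that for $\|T\|<\eps_0$,
$$\max_{y\in Y}|\Phi^T(y)-y|\leq Ce^{C|T|}\,\|T\|^{1/2}\,.$$
Thus $\Phi^{T_j}\to\id$ uniformly on $Y$ whenever $e^{2C|T_j|}\|T_j\|\to0$.
\end{Properties}
\end{theo}

\noindent See \S\ref{sec:dynamics} for the proof.

\subsection{Relation with previous results}

The model for Theorem \ref{thm:main} is the result on $\C P^n$ quoted above \cite{GG2}, which followed the work of Bramham \cite{Br} on the disk. Reeb flows with finitely many closed orbits are studied in dimension three in \cite{CGHHL}, and in higher dimensions in \cite{CGG2,CGG3,CGG4}, where the focus is on the number of closed orbits and on invariant sets near them. We rely on \cite{CGG3} in an essential way. The degree count in \S\ref{sec:degrees} is a variant of the index recurrence argument used there to find $n$ closed orbits, and we claim no novelty for it. The new material begins in \S\ref{sec:invertible}.

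Nonvanishing of powers in the Floer cohomology of Hamiltonian pseudo-rotations, and the use of the equivariant product for this purpose, appear in \cite{CGG1,Sh}. The commutation of $N$-th powers with the Batalin--Vilkovisky operator is an elementary relative of the covariant constancy of quantum Steenrod operations \cite{SW}.

The strong closing property was introduced by Irie \cite{Ir}, who proved it in dimension three. It was established for ellipsoids by Chaidez--Datta--Prasad--Tanny \cite{CDPT}, and for a class of Hamiltonian pseudo-rotations by \c{C}ineli--Seyfaddini \cite{CS}. Our deduction of Theorem \ref{thm:dynamics} from Theorem \ref{thm:main} follows the pattern of \cite{GG2,CS,JS}, and uses Mohnke's construction \cite{Mo} to pass from Lagrangians to Legendrians.

\subsection{Discussion}

Our results do not settle the Hofer--Zehnder conjecture for Reeb flows, which predicts that $q=n$; see \cite{CGG3,CGG4} for that question. They also leave open the case of general star-shaped domains. Dynamical convexity enters only through Theorem \ref{thm:rank} and Proposition \ref{prop:degrees}, but without it we do not know how to produce classes with nonzero powers. Finally, Katok's examples show that the torus in Corollary \ref{cor:torus} need not come from a smooth action on $Y$.

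\subsection{Overview of the paper}

In \S\ref{sec:background} we fix conventions and state the known results that we use. In \S\ref{sec:degrees} we compute the degree of $A_t$. Theorem \ref{thm:invertible} is proved in \S\ref{sec:invertible}, Theorem \ref{thm:main} and Corollary \ref{cor:torus} in \S\ref{sec:bounds}, and Theorem \ref{thm:dynamics} in \S\ref{sec:dynamics}.

\section{Background: Floer cohomology, its operations, and spectral invariants}\label{sec:background}

General references for \S\S\ref{subsec:floer}--\ref{subsec:relative} are \cite{Ab,CO,Ri}. Coefficients are in $\Z$ unless stated otherwise. We write $a=\min_i a_i$.

\subsection{Floer cohomology}\label{subsec:floer}

A Hamiltonian $K\colon S^1\times\R^{2n}\to\R$ is \tb{admissible of slope} $t$ if $K=tr+\mathrm{const}$ outside a compact set and $t\notin\Sigma$. We use the conventions
$$\omega(X_K,\cdot)=-dK\,,\qquad \mathcal A_K(x)=\int_0^1K(\tau,x(\tau))\,d\tau-\int x^*\lambda\,.$$
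If $K=k(r)$, an orbit on the level $r$ has action $k(r)-rk'(r)$. The Floer differential increases the action, and the degree is $n$ minus the Conley--Zehnder index. Up to canonical isomorphism the cohomology depends only on the slope, and we denote it by $A_t$.

\begin{Properties}
\item[Continuation] For $s\leq t$ there is a map $\iota\colon A_s\to A_t$, which is an isomorphism if $[s,t]\cap\Sigma=\emptyset$. The direct limit is $SH^*(\R^{2n})=0$.
\item[Product] If $t_1,\dots,t_l$ and their sum $t$ lie outside $\Sigma$, the sphere with $l+1$ punctures defines a product $A_{t_1}\otimes\dots\otimes A_{t_l}\to A_t$. It is graded commutative and compatible with $\iota$. It can be computed using any bracketing whose intermediate slopes avoid $\Sigma$. The slopes may have either sign, since the Floer equation at infinity is defined by a closed $1$-form on the domain.
\item[Unit] For $0<\delta<a$ the group $A_\delta\cong\Z$ is generated by a class $1$ of degree $0$. Multiplication by $1$ is the map $\iota$.
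\item[Duality] The Floer complex of slope $-t$ is dual to that of slope $t$, with degree $j$ corresponding to $2n-j$. If $0<\delta<a$ and $[t,t+\delta]\cap\Sigma=\emptyset$, the resulting pairing is the product $A_t\otimes A_{-t-\delta}\to A_{-\delta}\cong\Z$.
\end{Properties}

\subsection{Relative groups and the Batalin--Vilkovisky operator}\label{subsec:relative}

For small $\eta>0$ choose smooth convex functions $H=f(r)$ and $h=g(r)$ as follows. The function $f$ is constant near $0$ and $f(r)=r$ for $r\geq\eta$. The function $g$ vanishes on $[0,1]$, is strictly convex on $(1,1+\eta)$, and has derivative $1$ on $[1+\eta,\infty)$. Then $0\leq f-rf'\leq\eta$ and $g-rg'\leq -g'$.

For $s<t$ outside $\Sigma$ consider the Hamiltonian of slope $t$ given by
$$K_{s,t}=sH+(t-s)h\,.$$
Its $1$-periodic orbits are of two kinds. The inner ones lie in $\{r<\eta\}$ and have action at most $|s|\eta$ in absolute value. The outer ones lie on the levels where the slope $s+(t-s)g'(r)$ takes a value $\sigma\in\Sigma\cap(s,t)$, and have action at most $s-\sigma<0$. For small $\eta$ the inner orbits therefore span a subcomplex, which computes $A_s$. We let $A_{s,t}$ be the cohomology of the quotient. There is a long exact sequence
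\begin{equation}\label{eq:les}
\cdots\to A_s\xrightarrow{\ \iota\ }A_t\xrightarrow{\ \pi\ }A_{s,t}\xrightarrow{\ \partial\ }A_s\to\cdots\,,
\end{equation}
natural in $s$ and $t$, where $\partial$ has degree $1$. Loop rotation defines the Batalin--Vilkovisky operator $\Delta$, of degree $-1$, on all its terms. It commutes with the three maps up to sign.

We have $uH+K_{s,t}=K_{s+u,t+u}$, and the actions of the orbits of $uH$ tend to zero with $\eta$. Moreover $H$ and $h$ Poisson commute. Hence operations with such inputs, and homotopies between them, can be defined by small perturbations of flat connections $H\beta_1+h\beta_2$, with $\beta_1,\beta_2$ closed $1$-forms on the domain. They respect the action filtration up to an arbitrarily small error, and so descend to the quotient complexes. This gives products
$$A_u\otimes A_{s,t}\to A_{s+u,t+u}$$
compatible with \eqref{eq:les}, for which associativity and the seven-term Batalin--Vilkovisky relation hold. We need the following case of the latter. If $e\in A_u$ and $e'\in A_{u'}$ have even degree, $\Delta$ vanishes on $e$, $e'$ and $ee'$, and $y\in A_{s,t}$, then
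\begin{equation}\label{eq:bv}
\Delta(ee'y)=e\,\Delta(e'y)+e'\,\Delta(ey)-ee'\,\Delta y\,.
\end{equation}
All slopes which occur are of course assumed to avoid $\Sigma$.

\subsection{Local groups}\label{subsec:local}

Suppose that $\Sigma\cap(s,t)$ consists of one point $\sigma\neq0$. Then $A_{s,t}$ is the direct sum, over the pairs $(i,k)$ with $ka_i=\sigma$, of the local Floer cohomologies of the circles of orbits corresponding to $x_i^k$. Negative values of $k$ mean that the orbit is traversed backward.

\begin{lemma}\label{lem:cartan}
Let $P$ be the product of the multiplicities $|k|$ over these pairs. There is an operator $\vartheta$ of degree $1$ on $A_{s,t}$ with $\Delta\vartheta+\vartheta\Delta=P\cdot\id$.
\end{lemma}

\begin{proof}
The cylinders which define the summand of $x_i^k$ and its operations stay in a tubular neighborhood of a copy of $x_i$. Let $V$ be a fiber of this neighborhood, and let $\vartheta_V$ count cylinders $w$ with $w(0,0)\in V$. Letting the marked point turn once around $\{0\}\times S^1$ gives an operator of degree zero, which by the usual gluing argument is homotopic to $\pm(\Delta\vartheta_V+\vartheta_V\Delta)$. Only stationary cylinders contribute to this operator, each with the intersection number $k$ of its orbit with $V$. We take $\vartheta=\pm(P/k)\vartheta_V$ on this summand.
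\end{proof}

For a closed Reeb orbit $y$, let $E(y)$ be its local $S^1$-equivariant symplectic homology over $\Q$, graded by the Conley--Zehnder index, and let $\hat\mu(y)$ be its mean index. We use the following standard facts. For the first three see \cite{GG1,HM,GG3,CGG3}, and for the last one \cite{Lo,GG3}.

\begin{Properties}
\item[Splitting] The summand of $A_{s,t}\otimes\Q$ corresponding to $y$ is the sum of two copies of $E(y)$. A class of degree $j$ in $E(y)$ contributes in degrees $n-j$ and $n-j-1$.
\item[Support] The space $E(y)$ is supported in degrees $j$ with $|j-\hat\mu(y)|\leq n-1$.
\item[Periodicity] For $k\geq 1$ the space $E(x_i^k)$, with its grading lowered by $\mu_-(x_i^k)$, depends up to isomorphism only on $i$ and $\gcd(k,m)$.
\item[Iteration] Let $\varsigma$ be the odd $1$-periodic function with $\varsigma(\theta)=1-2\theta$ on $(0,1)$ and $\varsigma(0)=0$. Then for $k\geq1$,
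\begin{equation}\label{eq:iteration}
\mu_-(x_i^k)\leq k\hat\mu(x_i)+\sum_\theta\varsigma(k\theta)\,,
\end{equation}
where $e^{2\pi\sqrt{-1}\theta}$ runs over the Floquet multipliers of $x_i$ of the first kind on the unit circle.
\end{Properties}

\noindent The right-hand side of \eqref{eq:iteration} is the index of the nondegenerate part of the linearized flow. The unipotent part makes a nonpositive contribution to $\mu_-$.

\subsection{Rank and squares}

The following is the structural theorem of \c{C}ineli--Ginzburg--G\"urel. It is proved by combining index recurrence with the Smith inequality.

\begin{theo}[\cite{CGG3}]\label{thm:rank}
Under assumption \tb{(P)}, the Floer cohomology of slope $t$ is one-dimensional for every $t\in(0,\infty)\setminus\Sigma$ and over every field. \qed
\end{theo}

By universal coefficients and \textsc{Duality}, $A_t\cong\Z$ for all $t\in\R\setminus\Sigma$, and the pairings in \textsc{Duality} are unimodular. We denote the degree of $A_t$ by $-2d(t)$. Thus
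\begin{equation}\label{eq:dual-degree}
d=0\ \text{ on }(0,a)\,,\qquad d(-t)=-n-d(t)\,.
\end{equation}
Since $A_t$ lives in a single degree, $\Delta$ vanishes on it. For $y\in A_t$, or for an integer $y$, let $\nu(y)$ be the exponent of the largest power of $2$ dividing $y$, with $\nu(0)=\infty$. Note that $\nu(yy')\geq\nu(y)+\nu(y')$.

We also need Seidel's theorem. It concerns exact symplectomorphisms $\phi$ of a Liouville domain which preserve the Liouville form near the boundary, and for which $\phi^2$ is nondegenerate with no fixed point on the boundary. It applies to a generic admissible Hamiltonian of any slope $t$ with $2t\notin\Sigma$.

\begin{theo}[\cite{Se2}]\label{thm:seidel}
Over $\F_2$, the pair-of-pants product is the nonequivariant reduction of a map
$$H^*\big(\Z/2;CF^*(\phi)\otimes CF^*(\phi)\big)\to HF^*_{\Z/2}(\phi^2)\,.$$
This map is linear over $\F_2[[\xi]]$, where $\xi$ generates $H^1(B\Z/2;\F_2)$, and becomes an isomorphism after inverting $\xi$. \qed
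\end{theo}

\begin{coro}\label{cor:square}
If $t,2t\notin\Sigma$ and $d(2t)=2d(t)$, then $\nu(y^2)=0$ for every $y\in A_t$ with $\nu(y)=0$.
\end{coro}

\begin{proof}
On $\R^{2n}$ the map in Theorem \ref{thm:seidel} preserves the integer grading. Its source and target are free of rank one, generated in degrees $-4d(t)$ and $-2d(2t)$ respectively. These degrees agree and the map is nonzero, so it sends a generator to a generator. Now reduce modulo $\xi$.
\end{proof}

\subsection{Spectral invariants}\label{subsec:spectral}

Here the coefficients are $\F_2$. For $K$ admissible of slope $t$ and a nonzero class $e\in A_t\otimes\F_2$, let $\ell(e;K)$ be the supremum of the numbers $c$ such that $e$ is represented by a combination of orbits of action at least $c$. It is extended to degenerate $K$ by continuity. We write $K\sharp K'=K+K'\circ(\phi_K^\tau)^{-1}$ for the Hamiltonian generating the composition of the flows. The usual proofs \cite{Sc,FS,LZ} give the following.

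\begin{Properties}
\item[Spectrality] The number $\ell(e;K)$ belongs to the action spectrum of $K$, which is closed and nowhere dense.
\item[Continuity] If $K$ and $K'$ have the same slope and $K'\geq K+c$ for a constant $c$, then $\ell(e;K')\geq\ell(e;K)+c$.
\item[Triangle inequality] If $ee'\neq0$, then $\ell(ee';K\sharp K')\geq\ell(e;K)+\ell(e';K')$.
\end{Properties}

\noindent The direction of the last inequality reflects our cohomological convention.

If $G$ is compactly supported in $\{r<1\}$ and generates $\psi$, put
$$\ell_-(\psi)=\ell(1;G+\delta h)\,,\qquad 0<\delta<a\,.$$
This is the lower spectral invariant of $\psi$. It is nonpositive, monotone in $G$, and depends only on $\psi$. The spectral norm is
$$\gamma(\psi)=-\ell_-(\psi)-\ell_-(\psi^{-1})\,.$$
It is nondegenerate and conjugation invariant \cite{Vi,FS}. A ball of radius $\rho$ has spectral capacity at least $\pi\rho^2$ \cite{Vi,FS}, and every closed Lagrangian has positive spectral capacity \cite{CZ}.

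\section{The degrees of the Floer groups}\label{sec:degrees}

\subsection{Crossing a period}

Let $s<t$ lie outside $\Sigma$ and assume that $d(t)-d(s)\in\{0,1\}$. We define the \tb{transition map}
$$\Theta_{s,t}\colon A_s\to A_t$$
as follows. If $d(t)=d(s)$, it is $\iota$. If $d(t)=d(s)+1$, then $\iota=0$ and $A_{s,t}$ is the sum of two copies of $\Z$ in adjacent degrees. The upper one is identified with $A_s$ by $\partial$ and the lower one with $A_t$ by $\pi$. In this case $\Theta_{s,t}$ is induced by $\Delta$, that is,
$$\pi\,\Theta_{s,t}(\partial y)=\Delta y\,.$$
By naturality of \eqref{eq:les}, if $s<s'<t$ and $d(s)\leq d(s')\leq d(t)$, then
\begin{equation}\label{eq:composition}
\Theta_{s,t}=\Theta_{s',t}\circ\Theta_{s,s'}\,.
\end{equation}

\begin{lemma}\label{lem:wall}
Suppose that $\Sigma\cap(s,t)$ is a single nonzero point, and let $P$ be as in Lemma \ref{lem:cartan}. Then either $d(t)=d(s)$ and $A_{s,t}$ is finite, or $d(t)=d(s)+1$ and $A_{s,t}$ has rank two. In both cases $\Theta_{s,t}$ sends a generator to a generator multiplied by a divisor of $P$.
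\end{lemma}

\begin{proof}
If $\iota\neq0$, then $d(t)=d(s)$ and $A_{s,t}=\coker\iota$ is a finite cyclic group in a single degree. So $\Delta$ vanishes on it, and $P$ annihilates it by Lemma \ref{lem:cartan}.

If $\iota=0$, then $A_{s,t}$ is free of rank two. We have $\Delta\pi=0$ and $\partial\Delta=0$, because $\Delta$ vanishes on $A_t$ and $A_s$. On the other hand $\Delta\neq0$ by Lemma \ref{lem:cartan}. Hence $\Delta$ induces a nonzero map $A_s\to A_t$ of degree $-2$, and $d(t)=d(s)+1$. If $y$ generates the upper degree of $A_{s,t}$, then $\vartheta y=0$, so $Py=\vartheta\Delta y$. Any integer dividing $\Delta y$ therefore divides $P$.
\end{proof}

In particular $d$ is integer valued, and all the groups $A_t$ have even degree.

\subsection{The degree formula}

For $k\in\Z$ set
$$v_i(k)=\dim E\big(x_i^{\gcd(k,m)}\big)\,,\qquad w_i=\frac1m\sum_{k=1}^m v_i(k)\,.$$
The function $v_i$ is even and $m$-periodic. Define $V_i\colon\Z\to\Z$ by $V_i(0)=0$ and $V_i(k)-V_i(k-1)=v_i(k)$. Then
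\begin{equation}\label{eq:V}
V_i(k+k')=V_i(k)+w_ik'\quad\text{for }k'\in m\Z\,,\qquad V_i(-k-1)=-v_i(0)-V_i(k)\,.
\end{equation}

\begin{prop}\label{prop:degrees}
For every $t\in\R\setminus\Sigma$ we have $d(t)=\sum_iV_i\big(\lfloor t/a_i\rfloor\big)$.
\end{prop}

\begin{proof}
\textit{Step 1: positive slopes.} By \textsc{Splitting} and \textsc{Periodicity}, the relative group at a period $\sigma>0$ has rank $2\sum_{ka_i=\sigma}v_i(k)$. Lemma \ref{lem:wall} shows that this sum equals the jump of $d$ at $\sigma$ and is at most $1$. This proves the formula for $t>0$.

Call the orbit $x_i^k$, $k\geq1$, \emph{visible} if $v_i(k)=1$. We have seen that visible orbits have distinct periods, and we number them in order of increasing period. By \textsc{Splitting}, if $y$ is the $j$-th one, then $E(y)$ lives in degree
\begin{equation}\label{eq:visible}
\deg y=n-1+2j\,.
\end{equation}
Visible orbits exist, since otherwise all continuation maps between positive slopes would be rational isomorphisms, whereas their limit is zero.

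Put $\varrho=\sum_iw_i/a_i$, so that $d(t)=\varrho t+O(1)$ as $t\to+\infty$. If $w_i>0$, infinitely many iterates of $x_i$ are visible, and \eqref{eq:visible} together with \textsc{Support} gives
\begin{equation}\label{eq:ratio}
\hat\mu(x_i)=2\varrho a_i\,.
\end{equation}

By \eqref{eq:dual-degree} and \eqref{eq:V}, the formula for $t<0$ is equivalent to $R=n$, where $R=\sum_iv_i(0)$.

\medskip

\textit{Step 2: $R\leq n$.} By recurrence of linear flows on tori, there is a sequence of times $T\to\infty$ and of integers $k_i\in m\Z$ such that $k_ia_i-T\to0$, and $k_i\theta\to0$ modulo $1$ for every angle $\theta$ of $x_i$ occurring in \eqref{eq:iteration}. Put
$$M=\sum_iw_ik_i=\varrho T+o(1)\,.$$
Exactly $R$ of the orbits $x_i^{k_i}$ are visible, and their numbers are $M-R+1,\dots,M$. If $R\geq1$, the first of them has degree $n+1+2M-2R$, and mean index $2M+o(1)$ by \eqref{eq:ratio}. Now \textsc{Support} gives $n+1-2R\geq-(n-1)$, that is $R\leq n$.

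\medskip

\textit{Step 3: $R\geq n$.} Let $y=x_i^l$ be the first visible orbit and put $y'=x_i^{k_i-l}$. The first $M-R$ visible orbits are the orbits $x_j^{k_j-k}$ with $1\leq k<k_j$ and $v_j(k)=1$. Their periods are $T-ka_j+o(1)$. Hence $y'$ is the last of them, and
$$\deg y+\deg y'=(n+1)+(n-1+2M-2R)\,.$$
Dynamical convexity gives $\deg y\leq\mu_-(y)$. Since $\gcd(k_i-l,m)=\gcd(l,m)$, \textsc{Periodicity} then gives $\deg y'\leq\mu_-(y')$.

For each angle $\theta$ of $x_i$ we have $\varsigma(l\theta)+\varsigma((k_i-l)\theta)\to0$. Indeed, $\varsigma$ is odd; if $\theta$ is irrational then $\varsigma$ is continuous at $l\theta$, and if $\theta$ is rational then $k_i\theta\in\Z$. Therefore \eqref{eq:iteration} and \eqref{eq:ratio} yield
$$2n+2M-2R\leq\mu_-(y)+\mu_-(y')\leq k_i\hat\mu(x_i)+o(1)=2M+o(1)\,.$$
Thus $R\geq n$.
\end{proof}

\section{Invertible classes}\label{sec:invertible}

In this section we prove Theorem \ref{thm:invertible}.

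\subsection{Powers}

Assume $\|T\|<\eps$. Choose $k_i\in m\Z$ with $|T-k_ia_i|<\eps$, and put
$$u_\pm=\pm T+\eps\,,\qquad M=\sum_iw_ik_i\,.$$
For every $i$ and every integer $j\geq1$ we have
\begin{equation}\label{eq:near}
0<ju_\pm\mp jk_ia_i<2j\eps\,.
\end{equation}

\begin{lemma}\label{lem:powers}
Let $N$ be a power of $2$ with $2N\eps<a$. Then $ju_\pm\notin\Sigma$ for $1\leq j\leq N$, and a generator $e_\pm$ of $A_{u_\pm}$ satisfies $\nu(e_\pm^N)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:near}, the number $ju_\pm/a_i$ is not an integer and its integer part is $\pm jk_i$. Proposition \ref{prop:degrees} and \eqref{eq:V} give $d(ju_\pm)=\pm jM$. Apply Corollary \ref{cor:square} successively at the slopes $u_\pm,2u_\pm,\dots,(N/2)u_\pm$.
\end{proof}

\subsection{Powers commute with transition maps}

\begin{lemma}\label{lem:commute}
Let $e\in A_u$, $s<t$ and $N\geq1$. Assume that $ju\notin\Sigma$ for $1\leq j\leq N$, that $s+ju$ and $t+ju$ avoid $\Sigma$ for $0\leq j\leq N$, and that
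$$d(t+Nu)-d(s+Nu)=d(t)-d(s)\in\{0,1\}\,.$$
Then for every $y\in A_s$,
$$\Theta_{s+Nu,t+Nu}(e^Ny)\equiv e^N\,\Theta_{s,t}(y)\pmod N\,.$$
\end{lemma}

\begin{proof}
If the common difference is $0$, both transition maps are continuation maps and equality holds. Suppose it is $1$. For a class $\tilde y$ in a relative group write $[\Delta,e^j]\tilde y=\Delta(e^j\tilde y)-e^j\Delta\tilde y$. The powers of $e$ have even degree and are killed by $\Delta$, so \eqref{eq:bv} reads
$$[\Delta,e^{j+1}]=e\,[\Delta,e^j]+e^j\,[\Delta,e]\,.$$
By induction, $[\Delta,e^N]=Ne^{N-1}[\Delta,e]$. Take $\tilde y$ in the upper degree of $A_{s,t}$ with $\partial\tilde y=y$. Then $\partial(e^N\tilde y)=e^Ny$, and
$$\pi\,\Theta_{s+Nu,t+Nu}(e^Ny)=\Delta(e^N\tilde y)\equiv e^N\Delta\tilde y=\pi\big(e^N\Theta_{s,t}(y)\big)\pmod N\,.$$
This proves the lemma, because $\pi$ is an isomorphism onto the lower degree of $A_{s+Nu,t+Nu}$.
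\end{proof}

\subsection{Choice of constants}\label{subsec:constants}

We choose, in this order, numbers $S$, $B$, $N$, $\delta$ and $\eps_0$ depending only on the flow.

Pick $T_1>a$ with $\|T_1\|<a/5$ and put $S=T_1-a/5$. Lemma \ref{lem:powers}, applied to $T_1$, $\eps=a/5$ and the exponent $2$, shows that $S,2S\notin\Sigma$ and that a generator $z$ of $A_{-S}$ satisfies
\begin{equation}\label{eq:z}
\nu(z^2)=0\,.
\end{equation}
Next, set
$$B=\sum_i\nu\big(\lfloor S/a_i\rfloor!\big)\,,\qquad N=2^{B+1}\,.$$
Choose $0<\delta<a/3$ so that $S$ and $2S$ are at distance more than $2\delta$ from $\Sigma$, and distinct points of $\Sigma\cap[0,S]$ are more than $2\delta$ apart. There is then a subdivision
$$\delta=t_0<t_1<\dots<t_l=S-\delta$$
such that each $t_p$ is at distance at least $\delta$ from $\Sigma$, and each interval $(t_{p-1},t_p)$ contains at most one point of $\Sigma$. Finally, put $\eps_0=\delta/(2N)$.

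From now on $\|T\|<\eps<\eps_0$, and $e_\pm$ are the generators of Lemma \ref{lem:powers}. It follows from \eqref{eq:near} that if $\dist(t,\Sigma)\geq\delta$ and $0\leq j\leq N$, then
\begin{equation}\label{eq:shift}
t+ju_\pm\notin\Sigma\qquad\text{and}\qquad\Big\lfloor\frac{t+ju_\pm}{a_i}\Big\rfloor=\Big\lfloor\frac t{a_i}\Big\rfloor\pm jk_i\quad\text{for all }i\,.
\end{equation}

\subsection{Divisibility}

\begin{prop}\label{prop:divisible}
There are classes $y_\pm\in A_{-S-Nu_\pm}$ and integers $c_\pm$ with
$$e_\pm^N\,y_\pm=c_\pm z\qquad\text{and}\qquad\nu(c_\pm)\leq B\,.$$
\end{prop}

\begin{proof}
Fix the sign and abbreviate $e=e_\pm$, $U=Nu_\pm$.

\medskip

\textit{Step 1: propagation from slope $\delta$ to slope $S-\delta$.} By \eqref{eq:shift}, \eqref{eq:V} and Proposition \ref{prop:degrees}, we have $d(t_p+U)=d(t_p)\pm NM$. So $d$ has the same increment over $(t_{p-1}+U,t_p+U)$ as over $(t_{p-1},t_p)$, and this increment is $0$ or $1$ by Lemma \ref{lem:wall}. Composing the transition maps over the two subdivisions gives maps
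$$\Theta\colon A_\delta\to A_{S-\delta}\,,\qquad\Theta'\colon A_{\delta+U}\to A_{S-\delta+U}\,.$$
Applying Lemma \ref{lem:commute} to each interval, we obtain
\begin{equation}\label{eq:congruence}
\Theta'(e^N\cdot1)\equiv e^N\,\Theta(1)\pmod N\,.
\end{equation}

We estimate the left-hand side. By \eqref{eq:shift}, the multiples of $a_i$ in the interval $(\delta+U,S-\delta+U)$ are
$$(k\pm Nk_i)\,a_i\,,\qquad 1\leq k\leq\lfloor S/a_i\rfloor\,.$$
For such $k$ we have $\nu(k)\leq B<\nu(N)$, and hence $\nu(k\pm Nk_i)=\nu(k)$. In particular none of these multiples is zero. The function $d$ is nondecreasing by Proposition \ref{prop:degrees}. Thus \eqref{eq:composition} expresses $\Theta'$ as a composition of transition maps over intervals containing at most one point of $\Sigma$. By Lemma \ref{lem:wall}, $\Theta'$ raises $\nu$ by at most
$$\sum_i\sum_{k=1}^{\lfloor S/a_i\rfloor}\nu(k\pm Nk_i)=B\,.$$

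The interval $[U,U+\delta]$ avoids $\Sigma$, by \eqref{eq:near} and $2\delta<a$. So $\nu(e^N\cdot1)=0$ by \textsc{Unit} and Lemma \ref{lem:powers}. The left-hand side of \eqref{eq:congruence} therefore has valuation at most $B$. Since $B<\nu(N)$, we conclude that
$$\nu\big(e^N\,\Theta(1)\big)\leq B\,.$$

\textit{Step 2: duality.} Every point of $[S-\delta,S]$ is at distance at least $\delta$ from $\Sigma$. By \eqref{eq:shift}, the interval $[S-\delta+U,S+U]$ avoids $\Sigma$, so the product
$$A_{S-\delta+U}\otimes A_{-S-U}\to A_{-\delta}$$
is unimodular. If $y$ generates $A_{-S-U}$, it follows that
$$\nu(e^Ny)\leq\nu\big(\Theta(1)\cdot e^Ny\big)=\nu\big(e^N\Theta(1)\cdot y\big)\leq B\,.$$
As $e^Ny$ lies in $A_{-S}=\Z z$, this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:invertible}}

Write $e_+e_-=\kappa\cdot1\in A_{2\eps}$, where $\kappa\in\Z$. The slopes $2j\eps$ for $1\leq j\leq N$, and the slope $-2S-2N\eps$, avoid $\Sigma$ by the choice of $\delta$. We may therefore rearrange the product of the two identities of Proposition \ref{prop:divisible}:
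$$c_+c_-\,z^2=(e_+^Ny_+)(e_-^Ny_-)=(e_+e_-)^N(y_+y_-)=\kappa^N\,\iota(y_+y_-)\,.$$
By \eqref{eq:z}, the left-hand side has valuation at most $2B$. Hence
$$N\nu(\kappa)\leq2B<N\,,$$
and $\kappa$ is odd. \qed

\section{Proof of the spectral bounds}\label{sec:bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $\eps_0$ from \S\ref{subsec:constants}.

\medskip

\noindent\textsc{$\bullet$ Fixed points:} Suppose that $\Phi^T\chi_\sigma$ has no fixed point in $W^\circ$ for any $\sigma$. We show that $\gamma(\chi_1)\leq4\|T\|$. Let $G^\sigma$ be a continuous family of Hamiltonians generating the maps $\chi_\sigma$, with $G^0=0$, all supported in one compact subset of $W^\circ$. Take $\eta$ so small that this subset lies in $\{r>\eta\}$. Fix $\eps$ with $\|T\|<\eps<\eps_0$ and set
$$K_\pm=\pm TH+\eps h\,.$$
These Hamiltonians are admissible of slopes $u_\pm$. We reduce the classes $e_\pm$ modulo $2$, so that $e_-e_+=1$ by Theorem \ref{thm:invertible}.

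The action spectrum of $u_\pm H$ lies in $[-|u_\pm|\eta,|u_\pm|\eta]$. Since $h\geq H-1-\eta$, we have $K_\pm\geq u_\pm H-\eps(1+\eta)$. By \textsc{Spectrality} and \textsc{Continuity},
\begin{equation}\label{eq:lower}
\ell(e_\pm;K_\pm)\geq-\eps(1+\eta)-|u_\pm|\eta\,.
\end{equation}

The flow of $K_+\sharp G^\sigma$ preserves the region $\{\eta<r<1\}$. There its time-one map is $\Phi^T\chi_\sigma$, which has no fixed point. Outside this region the Hamiltonian equals $K_+$. Its action spectrum is thus independent of $\sigma$, and \textsc{Spectrality} and \textsc{Continuity} give
$$\ell(e_+;K_+\sharp G^1)=\ell(e_+;K_+)\,.$$
Now $K_-\sharp K_+\sharp G^1=G^1+2\eps h$. By the \textsc{Triangle inequality},
$$\ell_-(\chi_1)=\ell(e_-e_+;K_-\sharp K_+\sharp G^1)\geq\ell(e_-;K_-)+\ell(e_+;K_+)\,.$$
We insert \eqref{eq:lower}, let $\eta\to0$, and then let $\eps\to\|T\|$. This gives $\ell_-(\chi_1)\geq-2\|T\|$.

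The map $\Phi^{-T}\chi_\sigma^{-1}$ is conjugate to the inverse of $\Phi^T\chi_\sigma$, so it has no fixed point in $W^\circ$ either. The same argument applied to $-T$ gives $\ell_-(\chi_1^{-1})\geq-2\|T\|$. Hence $\gamma(\chi_1)\leq4\|T\|$.

\medskip

\noindent\textsc{$\bullet$ Almost periodicity:} For fixed $\psi$ both sides of the inequality are continuous in $T$, so we may assume $T\notin\Sigma$. Then $\Phi^T$ has no fixed point in $W^\circ$. Join the identity to $\psi$ by an isotopy $\psi_\sigma$ in $\Ham_c(W^\circ)$ and put
$$\chi_\sigma=\Phi^{-T}\psi_\sigma\Phi^T\psi_\sigma^{-1}\,.$$
This is a Hamiltonian isotopy with compact support in $W^\circ$. The map $\Phi^T\chi_\sigma$ is conjugate to $\Phi^T$ and so has no fixed point in $W^\circ$. By the \textsc{Fixed points} property, $\gamma(\chi_1)\leq4\|T\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
On any compact subset of $W^\circ$ the map $\Phi^T$ agrees with an element of $\Ham_c(W^\circ)$, so conjugation by $\Phi^T$ preserves $\gamma$. It follows that $D$ is symmetric and satisfies the triangle inequality. It is finite by Theorem \ref{thm:main} for small $T$ and subadditivity. If $D(0,T)=0$, then $\Phi^T$ commutes with all of $\Ham_c(W^\circ)$ and is therefore the identity. As $n\geq2$, assumption \tb{(P)} forces $T=0$. Thus $D$ is a metric.

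Let $\mathbb T$ be the closure of the image of $\R$ in $\prod_i\R/ma_i\Z$. It is a torus of dimension at most $q$. By Theorem \ref{thm:main}, the identity of $\R$ induces a continuous homomorphism from $\mathbb T$ to the completion of $(\R,D)$. Its image is compact and dense, so the completion is a quotient of $\mathbb T$ and hence a torus. It admits a continuous injective homomorphism from $\R$, so its dimension is at least $2$.
\end{proof}

\section{Proofs concerning dynamics}\label{sec:dynamics}

We now prove Theorem \ref{thm:dynamics}.

\medskip

\noindent\textsc{$\bullet$ Lagrangian recurrence:} Suppose $\Phi^T(Z)\cap Z=\emptyset$. This condition and the hypothesis on $\|T\|$ are open in $T$, so we may assume $T\notin\Sigma$. Let $U\subset W^\circ$ be a neighborhood of $Z$ displaced by $\Phi^T$. For any isotopy $\chi_\sigma$ supported in $U$, the maps $\Phi^T\chi_\sigma$ have no fixed point in $W^\circ$. Theorem \ref{thm:main} gives $c(Z)\leq4\|T\|$, a contradiction.

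A closed Lagrangian $L\subset\R^{2n}\setminus\{0\}$ can be moved into $W^\circ$ by a dilation, which commutes with the flow. The second assertion then follows from $c(L)>0$.

\medskip

\noindent\textsc{$\bullet$ Legendrian recurrence:} For small $\tau_0>0$ the map
$$\Lambda\times(0,1)\times(0,\tau_0)\to W^\circ\,,\qquad(y,\rho,\tau)\mapsto\sqrt\rho\;\Phi^\tau(y)$$
is an embedding which pulls $\omega$ back to $d\rho\wedge d\tau$. As in \cite{Mo}, the image of the product of $\Lambda$ with an embedded circle in $(0,1)\times(0,\tau_0)$ is a closed Lagrangian $L$. If $T>\tau_0$ and $\Phi^T(L)\cap L\neq\emptyset$, then $\Lambda$ has a Reeb chord whose length differs from $T$ by less than $\tau_0$. The claim follows from \textsc{Lagrangian recurrence}.

\medskip

\noindent\textsc{$\bullet$ Strong closing:} Identify $\R^{2n}\setminus\{0\}$ with $(0,\infty)\times Y$ by $(\rho,y)\mapsto\sqrt\rho\,y$, so that $r=\rho$ and $\lambda=\rho\alpha$. Let $\beta\colon(0,\infty)\to[0,1]$ be a nonzero smooth function supported in $[\frac14,\frac12]$. For some $\sigma_0\in(0,1]$ and all $\sigma\in[0,\sigma_0]$, the formula
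$$F_\sigma(\rho,y)=\big(\rho\,(1+\sigma\beta(\rho)b(y)),\,y\big)$$
defines a diffeomorphism supported in $[\frac14,\frac12]\times\supp b$. Put $r_\sigma=r\circ F_\sigma^{-1}$ and let $\Phi_\sigma^t$ be its Hamiltonian flow. Then $r_\sigma\leq r$, and $r_{\sigma_0}\neq r$. The form induced by $\lambda$ on the level $\{r_\sigma=\rho\}$ is $\rho\,(1+\sigma\beta(\rho)b)\,\alpha$.

Suppose that the conclusion fails. Then no periodic orbit of any $\Phi_\sigma^t$ meets $(0,\infty)\times\supp b$. All these orbits are therefore orbits of $\Phi^t$, and $\Phi_\sigma^T$ has no fixed point if $T\notin\Sigma$. We apply the \textsc{Fixed points} property to the isotopy $\sigma\mapsto\Phi^{-T}\Phi_\sigma^T$. Writing $\psi_T=\Phi^{-T}\Phi_{\sigma_0}^T$, we obtain
\begin{equation}\label{eq:closing}
\gamma(\psi_T)\leq4\|T\|\qquad\text{whenever }\|T\|<\eps_0\text{ and }T\notin\Sigma\,.
\end{equation}

On the other hand, the path $t\mapsto\psi_t$ is generated by the nonpositive Hamiltonian $(r_{\sigma_0}-r)\circ\Phi^t$. By monotonicity, for $t\geq0$ we have $\ell_-(\psi_t^{-1})=0$, while $\ell_-(\psi_t)$ is nonincreasing. Hence $\gamma(\psi_t)$ is nondecreasing. It is positive for small $t>0$, because then $\psi_t\neq\id$. This contradicts \eqref{eq:closing}, since there are arbitrarily large $T\notin\Sigma$ with $\|T\|$ arbitrarily small.

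\medskip

\noindent\textsc{$\bullet$ $C^0$-rigidity:} The vector field $X_r$ is homogeneous of degree one, so $\Phi^T$ is $e^{C_0|T|}$-Lipschitz for some $C_0>0$. Let $y\in\{r=\frac12\}$ and suppose that $\xi_0=|\Phi^T(y)-y|>0$. Note that $\xi_0$ is bounded by the diameter of $W$. For a small constant $c_0>0$ depending only on $W$, the closed ball of radius $c_0\xi_0e^{-C_0|T|}$ centered at $y$ lies in $W^\circ$ and is displaced by $\Phi^T$. By the first item of the theorem,
$$\pi c_0^2\,\xi_0^2\,e^{-2C_0|T|}\leq4\|T\|\,.$$
The estimate on $Y$ follows by dilation. \qed

\end{document}
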